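\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}

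\begin{document}
\title[Pencils of conics with two quadratic degenerate fibres]{Rational points on pencils of conics with many rational and two quadratic degenerate fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any number field, we show that the Brauer--Manin obstruction controls weak approximation on conic bundles whose degenerate fibres lie above arbitrarily many rational points and up to two quadratic points. With one quadratic point, we establish the fibration method for all pencils of rationally connected varieties. The proofs combine additive combinatorics with the half-dimensional sieve.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a number field and let $X\to\PP^1_k$ be a conic bundle surface, that is, a smooth projective surface fibred in conics. A conjecture of Colliot-Th\'el\`ene and Sansuc \cite{CS} predicts that $X(k)$ is dense in the Brauer--Manin set $X(\A_k)^\Br$. This would follow from Schinzel's hypothesis \cite{CSD}. It is known unconditionally when there are at most five geometric degenerate fibres, and for some surfaces with six. The introduction to \cite{BMS} gives the history.

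Browning, Matthiesen and Skorobogatov \cite{BMS} proved the conjecture for $k=\QQ$ and any number of degenerate fibres, provided that they all lie above rational points. Kai \cite{Kai} extended this to every number field, by way of the argument of Harpaz, Skorobogatov and Wittenberg \cite{HSW}. Very recently Achenjang and Woo \cite{AW}, building on work of Green and Sawhney \cite{GS}, allowed one further degenerate fibre defined over an imaginary quadratic field, when $k=\QQ$. We allow two quadratic fibres, with no restriction on the fields involved.

\begin{theorem}\label{t:1}
Let $X/\PP^1_k$ be a conic bundle surface over a number field $k$. Suppose that the degenerate fibres lie above $k$-points, except for at most two which lie above closed points of degree $2$. Then $X(k)$ is dense in $X(\A_k)^\Br$. If some degenerate fibre lies above a $k$-point, then $X(k)$ is Zariski dense in $X$.
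\end{theorem}

For example, the theorem covers smooth proper models of
$$
y^2-az^2=Q_1(t)Q_2(t)(t-e_1)\cdots(t-e_r),
$$
for any $a\in k^*$, any $e_1,\dots,e_r\in k$ and any quadratic polynomials $Q_1,Q_2\in k[t]$. This is new already for $k=\QQ$. The corresponding case of the homogeneous Schinzel hypothesis is open, and we do not prove it.

Theorem \ref{t:1} comes from a result on split values of binary forms. Let $P_1,\dots,P_r$ be distinct closed points of $\mathbb{A}^1_k$. Write $K_i=k(e_i)$ for the residue field of $P_i$, where $e_i$ is the value of the coordinate. Let $L_i/K_i$ be finite extensions and let $b_i\in K_i^*$. Consider the variety $\mathcal{W}_{\mathbf b}$ given by
\begin{equation}\label{eq:W}
0\neq u-e_iv=b_iN_{L_i/K_i}(y_i),\qquad i=1,\dots,r.
\end{equation}
We write $\oo$ for the ring of integers of $k$ and put $\QQ_\infty=\RR$.

\begin{theorem}\label{t:2}
Suppose that all the $P_i$ have degree $1$, except for either
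\begin{itemize}
\item[(A)] at most one point of degree $2$, with $L_i$ arbitrary; or
\item[(B)] two points of degree $2$, for each of which $[L_i:K_i]=2$.
\end{itemize}
Let $S$ be a finite set of primes, containing all primes up to a bound depending on the data. For $p\in S\cup\{\infty\}$, let $x_p\in(k\otimes\QQ_p)^2$ be the $(u,v)$-coordinate of a point of $\mathcal{W}_{\mathbf b}(k\otimes\QQ_p)$. Then there exist $x=(u,v)\in\oo[1/S]^2$ and $T>0$ such that:
\begin{itemize}
\item[(1)] $x$ is arbitrarily close to $x_p$ for $p\in S$, and $x/T$ is arbitrarily close to $x_\infty$;
\item[(2)] for each $i$, every prime of $K_i$ outside $S$ that divides $u-e_iv$ lies below a prime of $L_i$ of relative degree $1$.
\end{itemize}
\end{theorem}

The proof occupies \S\S\ref{s:nil}--\ref{s:split}. Like Browning and Heath-Brown \cite{BHB}, we create bilinear structure by multiplying norms together. In our case all factors but one are very small. In \S\ref{s:nil} we show that each small factor lowers the degree of any nilsequence with which the product correlates. The inverse theorem of Leng, Sah and Sawhney \cite{LSS} then gives Gowers uniformity. The use of small prime factors goes back to K\'atai \cite{Katai}. For bounded multiplicative functions it was combined with nilsequences by Frantzikinakis and Host \cite{FH} and by Sun \cite{Sun}.

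A small factor at one quadratic point lets us eliminate that point by Cauchy--Schwarz, as in \cite{FH,GS,AW}. In \S\ref{s:bil} we do this in the presence of a sieve weight, with exponent of distribution $\frac14$, at the other quadratic point. That exponent is too small to detect norms directly. However, the two points can exchange roles, as in Chen's switching argument \cite{Chen}, and Iwaniec's half-dimensional sieve \cite{Iw} is then just strong enough.

\medskip

Theorem \ref{t:2} also applies to fibres of higher dimension. Recall that a scheme over a field is {\em split} if it has a geometrically integral open subscheme \cite{Sk}. In the next two results, proved in \S\ref{s:des}, $X$ is a smooth, proper and geometrically integral variety over $k$, and $X\to\PP^1_k$ is a morphism with geometrically integral generic fibre.

\begin{theorem}\label{t:3}
Suppose that every fibre has a component of multiplicity $1$. Suppose that the non-split fibres lie above $k$-points, except for at most two, each of which lies above a point of degree $2$ and becomes split over a quadratic extension of the residue field. If all but finitely many $k$-fibres satisfy the Hasse principle and weak approximation, then $X(k)$ is dense in $X(\A_k)^\Br$.
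\end{theorem}

\begin{theorem}\label{t:4}
Suppose that the geometric generic fibre is rationally connected. Suppose that the non-split fibres lie above $k$-points, except for at most one which lies above a point of degree $2$. If $X_t(k)$ is dense in $X_t(\A_k)^\Br$ for all $k$-points $t$ of a Hilbert subset of $\PP^1_k$, then $X(k)$ is dense in $X(\A_k)^\Br$.
\end{theorem}

For $k=\QQ$ and no quadratic point, Theorem \ref{t:4} is due to Harpaz and Wittenberg \cite{HW}, using work of Matthiesen \cite{Mat}. Browning and Schindler \cite{BS} treated one rational and one quadratic point over $\QQ$. Harpaz, Wei and Wittenberg \cite{HWW} treated non-split loci of degree at most $2$, and certain ones of degree $3$, over any $k$. The results of \cite{Kai,AW} restrict the fields that split the fibres.

By Sansuc's theorem on torsors of tori \cite{San}, Theorem \ref{t:4} applies to smooth proper models of $N_{L/k}(y)=P(t)$. Here $L/k$ is any extension of number fields, and $P$ is any product of linear polynomials and a power of one quadratic polynomial. This extends \cite{BHB,BM}.

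The full conjecture of Colliot-Th\'el\`ene and Sansuc remains open. Our method does not reach a third quadratic point, or a point of degree $3$.

\section{Uniformity of multiplicative convolutions}\label{s:nil}

Let $n=[k:\QQ]$, let $T$ be a large parameter, and put
$$
\LL=\log\log T,\qquad z=\exp\big((\log T)^{1/10}\big).
$$
Implied constants may depend on all fixed data. We write $U\lesssim V$ for $U\ll V(\log T)^{O(1)}$. Each ring of integers is identified with some $\ZZ^m$ by a fixed basis, which also fixes a sup norm $|\cdot|$ and a Lebesgue measure. If $\tau$ counts ideal divisors, then $\sum_{0<|\xi|\ll Y}\tau(\xi)^C\lesssim Y^m$ for fixed $C$ and $1\leq Y\leq T$.

We put $(a*b)(x)=\sum_{\alpha y=x}a(\alpha)b(y)$ and $\Delta_hF(x)=F(x)\overline{F(x+h)}$. The Gowers norms of a finitely supported function on $\oo$ are normalised by
$$
\|F\|_{U^s(T)}^{2^s}=T^{-n(s+1)}\sum_{x,h_1,\dots,h_s\in\oo}\Delta_{h_1}\cdots\Delta_{h_s}F(x).
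$$
A {\em progression of modulus $q$} is the intersection of a box with a coset of $q\oo$, for a positive integer $q$.

\begin{proposition}\label{p:unif}
For each $s\geq1$ there are constants $3\leq c_1<\dots<c_s$ with the following property. Put $A_j=\exp(\LL^{c_j})$ and let $Y\asymp T/(A_1\cdots A_s)$. Let $a_j$ be the indicator function of a set of $\alpha\in\oo$ with $0<|\alpha|\ll A_j$, at most $O(\log T)$ of which divide any given non-zero element of size $O(T)$. Let $b\lesssim1$ be supported on $0<|y|\ll Y$, and suppose that $\sum_{y\in P}b(y)\ll Y^nz^{-1/2}$ for all progressions $P$ of modulus at most $z$. Then
$$
\|a_1*\dots*a_s*b\|_{U^{s+1}(T)}\ll\exp(-\LL^3).
$$
\end{proposition}

We use the language of \cite{GT}. A nilsequence of degree $s$ on $\ZZ^n$ is a function $\varphi(x)=F(g(x)\Gamma)$. Here $G/\Gamma$ is a nilmanifold, with $G$ connected and simply connected, carrying a rational filtration $G=G_0=G_1\supseteq\dots\supseteq G_{s+1}=1$. The sequence $g$ is polynomial. In terms of the Lie algebras $\fg_i$, this means that $\log g=\sum_{i\leq s}p_i$, where $p_i$ is a homogeneous polynomial of degree $i$ with coefficients in $\fg_i$. A nilsequence of degree $0$ is a constant.

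For $B\geq10$, we say that $\varphi$ has {\em complexity $B$} if $\dim G\leq\log B$, there is a $B$-rational Mal'cev basis adapted to the filtration, and $F$ has Lipschitz norm at most $B$. We write $B^*$ for any quantity $\exp((\log B)^{O(1)})$. We say that $\varphi$ is {\em vertical} if $F(\exp(Z)x)=e^{2\pi i\xi(Z)}F(x)$ for some linear form $\xi$ and all $Z\in\fg_s$. We need three known facts.
\begin{itemize}
\item[(N1)] If $|f|\leq1$, $f$ is supported on $|x|\ll T$, and $\|f\|_{U^{s+1}(T)}\geq1/B$, then $|\sum f\varphi|\geq T^n/B^*$ for some $\varphi$ of degree $s$ and complexity $B^*$.
\item[(N2)] A nilsequence of complexity $B$ is uniformly within $B^{-2}$ of a sum of $B^*$ vertical nilsequences of the same degree and complexity $B^*$.
\item[(N3)] The following operations take complexity $B$ to complexity $B^*$: products of $O(1)$ factors; left translation by elements with Mal'cev coordinates in $[0,1)$; restriction to a subgroup with a $B^{O(1)}$-rational filtration; and passage to the quotient by the last group of the filtration, when it preserves the function.
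\end{itemize}
For $n=1$, (N1) is \cite[Thm.~1.2]{LSS}. The general case follows on applying the map $x\mapsto\sum x_jD^{j-1}$, where $D\asymp T$ is an integer large enough for the map to be a Freiman isomorphism on a box containing the support. Facts (N2) and (N3) come from \cite[\S3 and App.~A]{GT}, with the dependence on the dimension supplied by \cite[Apps.~A and B]{Leng}.

The next result is a quantitative instance of the calculus of symbols in \cite[App.~E]{GTZ}. We write $\varphi^{[1]}=\varphi$ and $\varphi^{[-1]}=\overline\varphi$.

\begin{lemma}\label{l:cancel}
Let $\varphi$ be a vertical nilsequence on $\oo$ of degree $s\geq1$ and complexity $B$. For $1\leq j\leq J=O(1)$, let $\ve_j=\pm1$ and let $m_j,t_j\in\oo$, with $|m_j|\leq B$. Suppose that $\sum_j\ve_jm_j^{\otimes s}=0$ in the $s$-fold tensor power of $k$ over $\QQ$. Then $y\mapsto\prod_j\varphi^{[\ve_j]}(m_jy+t_j)$ is a nilsequence of degree $s-1$ and complexity $B^*$.
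\end{lemma}

\begin{proof}
Write $g(t_j)=u_j\gamma_j$, where $\gamma_j\in\Gamma$ and $u_j$ has coordinates in $[0,1)$. Put $g_j(y)=u_j^{-1}g(m_jy+t_j)\gamma_j^{-1}$, so that $g_j(0)=1$. In the Baker--Campbell--Hausdorff expansion of $\log g_j(y)$, every non-zero bracket involves $\log u_j$ or $\log\gamma_j$. Hence, for $i\geq1$, the part of $\log g_j(y)$ of degree $i$ is congruent to $p_i(m_jy)$ modulo $\fg_{i+1}$.

Let $V_i\subset\RR^J$ consist of the vectors $(P(m_j))_j$, where $P$ runs over homogeneous polynomials of degree $i$ on $\RR^n$. Put
$$
\fh_i=V_i\otimes\fg_i+\fg_{i+1}^J\subset\fg^J.
$$
Coordinatewise multiplication maps $V_i\times V_l$ into $V_{i+l}$. Thus the $\fh_i$ form a $B^{O(1)}$-rational filtration of $\fh_1$, and $(g_j)_j$ is a polynomial sequence for it. By hypothesis $\sum_j\ve_jv_j=0$ for all $(v_j)\in V_s$. Therefore the function $\prod_jF^{[\ve_j]}(u_jx_j\Gamma)$ is invariant under $\exp\fh_s$. Passing to $\exp\fh_1/\exp\fh_s$ and using (N3) gives the result.
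\end{proof}

\begin{lemma}\label{l:lower}
Let $a,b$ be $1$-bounded functions on $\oo$, supported on $|\alpha|\ll A$ and $|y|\ll Y$ respectively, where $T^{1/2}\leq Y\leq T$. Let $\varphi$ have degree $s\geq1$ and complexity $B\geq\log T$, and suppose that
$$
\Big|\sum_{\alpha,y}a(\alpha)b(y)\varphi(\alpha y)\Big|\geq(AY)^n/B.
$$
Assume that $\exp((\log B)^C)\leq A\leq z$, for a large enough constant $C$. Then $|\sum b\psi|\geq Y^n/A^*$ for a function $\psi$ of the following kind. If $s\geq2$, it is a nilsequence of degree $s-1$ and complexity $A^*$. If $s=1$, it is the indicator function of a progression of modulus $A^{O(1)}$.
\end{lemma}

\begin{proof}
By (N2), after replacing $B$ by $B^*$, we may assume that $\varphi$ is vertical and $1$-bounded, and that $A\geq B^3$. There is some $\alpha_0$ with $|\alpha_0|\ll A$ and $|\sum_yb(y)\varphi(\alpha_0y)|\gg Y^n/B$. Let $\mathcal Y$ be a cube of side $\asymp Y$ containing the support of $b$. By Cauchy--Schwarz, there are $\gg A^{2n}/B^2$ pairs $\alpha,\alpha'$ of size $O(A)$ for which $\Psi(y)=\varphi(\alpha y)\overline{\varphi(\alpha'y)}$ satisfies
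\begin{equation}\label{eq:bias}
\Big|\E_{y\in\mathcal Y}\Psi(y)\Big|\gg B^{-2}.
\end{equation}
The element $\vartheta=\alpha^{\otimes s}-\alpha'^{\otimes s}$ of $k^{\otimes s}$ is invertible unless $\prod\sigma_i(\alpha)=\prod\sigma_i(\alpha')$ for some complex embeddings $\sigma_1,\dots,\sigma_s$. This excludes only $O(A^{2n-1})$ pairs. Fix a pair satisfying \eqref{eq:bias} for which $\vartheta$ is invertible.

The $\QQ$-span of the tensors $m^{\otimes s}$ is a subalgebra, on which $\vartheta$ acts bijectively. Fix a basis for it of the form $w_l^{\otimes s}$, with $w_l\in\oo$. Cramer's rule gives integers $q>0$ and $n_l$, of size $A^{O(1)}$, such that $(q\alpha_0)^{\otimes s}+\vartheta\sum_ls!\,n_lw_l^{\otimes s}=0$. Now
$$
s!\,n_l=\sum_{\omega\in\{0,1\}^s}(-1)^{s-\omega_1-\dots-\omega_s}(\omega_1n_l+\omega_2+\dots+\omega_s)^s.
$$
Hence there are $J=O(1)$ signs $\ve_j$ and elements $m_j\in\oo$ of size $A^{O(1)}$ with
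\begin{equation}\label{eq:tensor}
(q\alpha_0)^{\otimes s}+\sum_{j=1}^J\ve_j\big((\alpha m_j)^{\otimes s}-(\alpha'm_j)^{\otimes s}\big)=0.
\end{equation}

Let $H=Y/A^{C'}$, where $C'$ is a large constant. Averaging over translates, we find $t_0\in\oo$ such that $b(qy+t_0)\varphi(\alpha_0(qy+t_0))$ has mean of modulus $\gg1/B$ on $|y|\leq H$. For such $y$, the mean of $\Psi(m_jy+t)$ over $t\in\mathcal Y$ is $1+O(1/A)$ times the mean in \eqref{eq:bias}. Averaging over independent $t_1,\dots,t_J\in\mathcal Y$, we deduce that for some choice of them the function
$$
\psi_0(y)=\varphi(\alpha_0(qy+t_0))\prod_{j=1}^J\Psi^{[\ve_j]}(m_jy+t_j)
$$
satisfies $|\sum_{|y|\leq H}b(qy+t_0)\psi_0(y)|\gg H^nB^{-2J-1}$. By \eqref{eq:tensor} and Lemma \ref{l:cancel}, $\psi_0$ has degree $s-1$ and complexity $A^*$. This settles the case $s=1$.

If $s\geq2$, polynomial sequences extend to real arguments, so $\psi_0((x-t_0)/q)$ extends to a nilsequence in $x\in\oo$ of the same degree and complexity. The indicator function of $\{qy+t_0:|y|\leq H\}$ has Fourier transform of $L^1$-norm $O((\log T)^n)$. We may therefore replace it by an additive character, which we absorb into the nilsequence.
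\end{proof}

\begin{proof}[Proof of Proposition \ref{p:unif}]
The functions $b^{(j)}=a_{j+1}*\dots*a_s*b$ are $\lesssim1$, so they become $1$-bounded on division by a power of $\log T$. Suppose that the conclusion fails. By (N1), $b^{(0)}$ correlates with a nilsequence of degree $s$ as in Lemma \ref{l:lower}, with $B=\exp(\LL^{O(1)})$. Take $c_1$ large enough for that lemma to apply with $A=A_1$. Then $b^{(1)}$ correlates with a nilsequence of degree $s-1$, with $B=A_1^*$. Take $c_2$ large in terms of $c_1$, and continue. After $s$ steps we obtain a progression $P$ of modulus $A_s^{O(1)}$ with $|\sum_Pb|\geq Y^n/A_s^*$. Since $A_s^*=z^{o(1)}$, this contradicts the hypothesis.
\end{proof}

\section{Weights supported on norms}\label{s:wt}

We are free to choose $T$, and we use this to avoid exceptional zeros, as in \cite{Maier}. By Page's theorem there is $c_0>0$ such that the Dirichlet $L$-functions of real primitive characters of conductor at most $\exp\sqrt{\log T}$ have, between them, at most one real zero above $1-2c_0/\sqrt{\log T}$. Call $T$ {\em good} if they have none above $1-c_0/\sqrt{\log T}$. If $T$ is not good, it becomes good on being increased until the offending zero equals $1-c_0/\sqrt{\log T}$. From now on $T$ tends to infinity through good values. We also fix a small absolute constant $\eta>0$, to be chosen in \S\ref{s:split}.

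A {\em test function} is a function $0\leq W\ll1$ on $\RR^m$, with bounded support and Lipschitz constant $O(z)$. Let $K$ be a fixed number field of degree $m$, with Euler function $\phi_K$, and let $\kappa_K$ be the residue of $\zeta_K$ at $1$. For a non-zero ideal $\fc$, put $\Lambda_\fc(\xi)=\log\N(\xi\fc^{-1})$ if $\xi\fc^{-1}$ is a prime ideal, and $\Lambda_\fc(\xi)=0$ otherwise.

\begin{lemma}\label{l:pnt}
Suppose that $Y\leq T$ and $Y^m\geq T^\eta\N\fc$. Let $q\ll\exp((\log T)^{1/3})$ be a positive integer and let $\xi_0$ generate $\fc/q\fc$. If $W$ is a test function supported in a fixed compact subset of $(K\otimes\RR)^*$, then for some $c>0$ we have, uniformly in $\fc$,
$$
\sum_{\xi\equiv\xi_0\bmod q\fc}W(\xi/Y)\Lambda_\fc(\xi)=\frac{Y^m}{\kappa_K\N\fc}\Big(\frac{1}{\phi_K(q)}\int W+O\big(e^{-c\sqrt{\log T}}\big)\Big).
$$
\end{lemma}

\begin{proof}
Kai's form of Mitsui's theorem \cite[\S3.1]{KaiM} gives this formula, uniformly in $\fc$, for indicator functions of convex sets. There is one additional term, of relative size $O((Y^m/\N\fc)^{\beta-1})$, if a real Hecke character modulo $q$ has an exceptional zero $\beta$. Such a $\beta$ is a zero of $\zeta_{K'}$, where $[K':K]\leq2$ and $K'$ has discriminant $O(q^m)$. By \cite[Lemma 8]{Stark}, either $1-\beta\gg1/\log 2q$, or $\beta$ is a zero of the zeta function of a quadratic subfield of $K'$. Since $T$ is good, $1-\beta\gg1/\sqrt{\log T}$ in both cases, and the additional term is absorbed by the error. To pass to $W$, cut its support into cubes of side $\exp(-c'\sqrt{\log T})$, with $c'$ small.
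\end{proof}

For a lattice $\Gamma_0\cong\ZZ^m$, put $\widehat\Gamma_0=\prod_{p\leq z}\Gamma_0\otimes\ZZ_p$, with Haar probability measure $\mu$. A {\em sifted set} $\cS\subset\widehat\Gamma_0$ is defined by a congruence condition to a modulus $q_0\leq z^{O(1)}$, together with the removal of $O(p^{m-1})$ classes modulo each prime $p\leq z$ not dividing $q_0$.

\begin{lemma}\label{l:sift}
Let $h\geq0$ be a function on $\Gamma_0$ and let $\nu\leq z\mu$ be a probability measure on $\widehat\Gamma_0$. Let $H>0$ and $0\leq I\ll1$. Suppose that
$$
\sum_{y\in\mathcal C}h(y)=H\big(I\nu(\mathcal C)+O(e^{-(\log T)^{2/5}})\big)
$$
for every residue class $\mathcal C$ to a $z$-smooth modulus at most $\exp((\log T)^{1/3})$. Then $\sum_{y\in\cS}h(y)=H(I\nu(\cS)+O(1/z))$ for every sifted set $\cS$.
\end{lemma}

\begin{proof}
We may absorb any bounded set of primes into $q_0$. Apply the fundamental lemma of sieve theory \cite[Ch.~6]{FI} with level $D=\exp((\log T)^{1/4})$. It places $1_\cS$ between two signed sums of $D^{O(1)}$ indicator functions of classes to moduli at most $q_0D$. Their difference has $\mu$-integral $O(e^{-\log D/\log z})=O(z^{-2})$. Now sum both against $h$.
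\end{proof}

We record two cases. First, let $\Gamma_0$ be an $\oo$-module and let $\Gamma$ be a subgroup whose index has no prime factor $p\leq z$. Suppose that $d\Gamma_0\subset\Gamma$ for some $d\in\oo$ with $0<|d|\leq T^{1-\eta}$. By Minkowski's theorem this holds for any $\oo$-submodule of index at most $T^{n(1-2\eta)}$. Since $qd\Gamma_0$ has a fundamental domain of diameter $O(q|d|)$, comparison with Riemann sums and Lemma \ref{l:sift} give
\begin{equation}\label{eq:lat}
\sum_{y\in\cS\cap\Gamma}W(y/Y)=\frac{Y^m}{[\Gamma_0:\Gamma]}\Big(\mu(\cS)\int W+O(1/z)\Big),\qquad Y\geq T/z.
\end{equation}
Second, in Lemma \ref{l:pnt}, suppose that the part of $\fc$ above the primes $p\leq z$ is fixed. If $\cU$ is the set of generators of $\widehat\fc$, then
\begin{equation}\label{eq:prime}
\sum_{\xi\in\cS}W(\xi/Y)\Lambda_\fc(\xi)=\frac{Y^m}{\kappa_K\N\fc}\Big(\frac{\mu(\cS\cap\cU)}{\mu(\cU)}\int W+O(1/z)\Big).
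\end{equation}

\medskip

We now turn to the data of Theorem \ref{t:2}. We may adjoin points with $L_i=K_i$ and move the $x_p$ slightly. So we assume that $r\geq4$, that $P_1,P_2$ have degree $2$, and that the other points have degree $1$. In case (A) we have $L_2=K_2$. Let $\oo_i$ be the ring of integers of $K_i$, and put
$$
n_i=[K_i:\QQ],\qquad d_i=[L_i:K_i],\qquad \ell_i(u,v)=(u-e_iv)/b_i.
$$
Outside $S$, the fields $L_i$ are unramified, the $b_i$ are units, and the $e_i$ and their $k$-conjugates are integral with distinct reductions. Thus for $p\notin S$ the map $\ell_i:\oo^2\otimes\ZZ_p\to\oo_i\otimes\ZZ_p$ is surjective, and it is bijective for $i=1,2$.

Write $\ell_i(x_p)=N_{L_i/K_i}(y_{i,p})$. Scaling the $x_p$ and then the $\ell_i$ by suitable powers of $\prod_{p\in S}p$, we may assume that $x_p$ and $y_{i,p}$ are integral for $p\in S$, and that $\ell_i(\oo^2)\subset\oo_i$. Let $\fc_i$ be the ideal of $L_i$, supported above $S$, that is generated locally by the $y_{i,p}$.

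Let $M$ be a large fixed power of $\prod_{p\in S}p$, and put
$$
\Omega_i=\prod_{p\in S}y_{i,p}(1+M\oo_{L_i}\otimes\ZZ_p),\qquad
\cU_i=N_{L_i/K_i}(\Omega_i)\times\prod_{p\leq z,\ p\notin S}(\oo_i\otimes\ZZ_p)^*.
$$
Let $W_i\geq0$ be a smooth function supported close to $y_{i,\infty}$ and positive at that point. The norm is a submersion there. It therefore pushes $W_i$ forward to a smooth density $\sigma_i$, supported close to $\ell_i(x_\infty)$ and positive at that point.

A {\em multiplier of size $A$} for the index $i$ is an element $\alpha=N_{L_i/K_i}(\gamma)$, where $\gamma\in\oo_{L_i}$ has prime absolute norm, $\gamma\equiv1\bmod M$, and $|A^{-1/d_i}\gamma-1|<\delta$. Here $\delta>0$ is fixed, and small in terms of all other fixed choices. An ideal has $O(1)$ generators in such a region. Hence Mitsui's theorem for a fixed modulus \cite[\S1.2]{KaiM} shows that there are $\gg A^{n_i}/\log A$ multipliers. Moreover, $O(\log T)$ of them divide any given non-zero element of size $O(T)$.

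Let $s$ be the integer provided by Lemma \ref{l:concat} below for $t=2r-4$, and let $A_1,\dots,A_s$ be as in Proposition \ref{p:unif}. Put $A_0=\exp(\LL^2)$. For $i=1,2$, let $a_i$ be the indicator function of the multipliers of size $4^iA_0$. For $i\geq3$, let $a_i$ be the convolution of the indicator functions of the multipliers of sizes $4^iA_1,\dots,4^iA_s$. Let $Y_i$ be $T$ divided by the product of the sizes used for $i$. Multipliers from different sets lie above different rational primes, all less than $z$.

Define functions on $\oo_i$ by
$$
g_i(y)=\kappa_{L_i}\phi_{L_i}(M)\N\fc_i\sum_\xi W_i\big(\xi/Y_i^{1/d_i}\big)\Lambda_{\fc_i}(\xi),\qquad
g_i^\sharp(y)=\sigma_i(y/Y_i)\frac{1_{\cU_i}(y)}{\mu(\cU_i)}.
$$
The sum is over $\xi\in\fc_i\cap\Omega_i$ such that $N_{L_i/K_i}(\xi)=y$ and $\xi\fc_i^{-1}$ has prime absolute norm. It has $O(1)$ non-zero terms. Let $\rho(y)=1$ if $y\neq0$ is coprime to all $p\leq z$ outside $S$, and $\rho(y)=0$ otherwise. Put
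$$
f_i=a_i*g_i,\qquad f_i^\sharp=a_i*g_i^\sharp,\qquad \rho_i=a_i*\rho,
$$
and, for $x\in\oo^2$,
$$
w(x)=\prod_{i\geq3}f_i(\ell_ix),\qquad w^\sharp(x)=\prod_{i\geq3}f_i^\sharp(\ell_ix).
$$
All these functions are non-negative and $\lesssim1$, and $f_i^\sharp\lesssim\rho_i$. Since $\ell_3,\ell_4$ are independent, every $x$ in the support of $w$ or $w^\sharp$ satisfies condition (1) of Theorem \ref{t:2}, to any prescribed accuracy. If $f_i(\ell_ix)>0$, then $x$ satisfies condition (2) for the index $i$.

The norm pushes Haar measure on $\Omega_i\times\prod_{p\leq z,\,p\notin S}(\oo_{L_i}\otimes\ZZ_p)^*$ forward to Haar measure on $\cU_i$. Prime ideals of higher degree contribute $\lesssim Y_i^{n_i/2}$ in Lemma \ref{l:pnt} for $L_i$. So that lemma, Lemma \ref{l:sift} and \eqref{eq:lat} give
\begin{equation}\label{eq:model}
\sum_{y\in\cS}W(y/Y_i)\big(g_i(y)-g_i^\sharp(y)\big)\lesssim Y_i^{n_i}/z
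\end{equation}
for every sifted set $\cS$ and test function $W$. Approximating boxes by test functions, we see that Proposition \ref{p:unif} applies. Thus
\begin{equation}\label{eq:gowers}
\|f_i-f_i^\sharp\|_{U^{s+1}(T)}\ll\exp(-\LL^3),\qquad i\geq3.
\end{equation}

We shall often apply \eqref{eq:lat}--\eqref{eq:model} to products of the functions $f_i^\sharp$ and $\rho_i$ that include $w^\sharp$. Once all multipliers are fixed, such a product is a constant $\lesssim1$ times a test function times the indicator function of a sifted set. This holds in the variable $x$, and also in the variable $\ell_i(x)/\alpha$ for $i\in\{1,2\}$ and a multiplier $\alpha$ for $i$. There are $z^{o(1)}$ choices of multipliers, so the errors still save $z^{1/2}$ after summation.

\begin{lemma}\label{l:main}
We have $\sum_{x\in\oo^2}\prod_{i=1}^rf_i^\sharp(\ell_ix)\gg T^{2n}(\log T)^{-O(1)}$.
\end{lemma}

\begin{proof}
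Fix all the multipliers, and let $\Pi$ be the product of their absolute norms. Apply \eqref{eq:lat}. The integral is $\gg1$ because $\delta$ is small. The multipliers for $i$ preserve $N_{L_i/K_i}(\Omega_i)$, so the local measures at $S$ are $\gg1$. At a prime $p\notin S$ with $p\nmid\Pi$, the local measure is $1+O(1/p)$.

If $p\mid\Pi$, then exactly one multiplier $\alpha$ lies above $p$, say for the index $i$. The condition $\alpha\mid\ell_ix$ defines a subgroup of index $p$, on which $\ell_i/\alpha$ is locally surjective. Since the points have distinct reductions, no $\ell_j$ with $j\neq i$ vanishes on this subgroup modulo a prime above $p$. So the local measure is $p^{-1}(1+O(1/p))$.

As $S$ contains all small primes, our fixed multipliers contribute $\gg T^{2n}\Pi^{-1}(\log z)^{-O(1)}$. Finally, the sum of $\Pi^{-1}$ over all choices is $\gg(\log T)^{-O(1)}$.
\end{proof}

\section{A bilinear estimate}\label{s:bil}

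Put $R=T^{2n}$, and call a quantity {\em negligible} if it is $O(R(\log T)^{-C})$ for every $C$. Call a prime ideal {\em large} if it lies above a rational prime exceeding $z$. A {\em divisor sum of level $D$} is a real function $\omega(\xi)=\sum_{\fd\mid\xi}\omega_\fd$, where $\omega_\fd\lesssim1$ and $\fd$ runs over square-free products of large primes with $\N\fd\leq D$. Its {\em mean} is $\langle\omega\rangle=\sum_\fd\omega_\fd/\N\fd$.

\begin{proposition}\label{p:bil}
Let $\{i,j\}=\{1,2\}$. Let $h\lesssim1$ be any function on $\oo_i$, and let $\omega$ be a divisor sum on $\oo_j$ of level $R^{1/4-\eta}$. Then
$$
\sum_{x\in\oo^2}(a_i*h)(\ell_ix)\,\rho_j(\ell_jx)\Big(\omega(\ell_jx)w(x)-\langle\omega\rangle w^\sharp(x)\Big)
$$
is negligible.
\end{proposition}

We need two lemmas. The first is a form of the generalised von Neumann inequality.

\begin{lemma}\label{l:vn}
Let $t\geq3$, and let $\theta_1,\dots,\theta_t:\oo^2\to\oo$ be pairwise non-proportional linear forms with coefficients of size $O(A)$. If $F_1,\dots,F_t$ are $1$-bounded and supported on $|x|\ll H$, then
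$$
\sum_{y\in\oo^2}\prod_{l=1}^tF_l(\theta_ly)\ll A^{O(1)}H^{2n}\|F_1\|_{U^{t-1}(H)}.
$$
\end{lemma}

\begin{proof}
For $l\geq2$, choose a non-zero $v_l\in\ker\theta_l$ of size $O(A)$. Replace $y$ by $y+\sum h_lv_l$ and average over $h_l\in\oo$ with $|h_l|\leq H$. Only $y$ with $|y|\ll A^{O(1)}H$ contribute. Fix $y$ and use the variables $h_l'=\theta_1(v_l)h_l$. The first factor is $F_1(\theta_1y+\sum h'_l)$, and for $l\geq2$ the $l$th factor does not involve $h_l'$. The constraints on $h_l'$ can be absorbed into a factor with index different from $1$ and $l$. Now work in $\oo/q\oo$, with $q\ll A^{O(1)}H$ large enough to avoid wraparound, and apply Cauchy--Schwarz once for each $h'_l$.
\end{proof}

For $Q\geq1$, let $\mathcal D(Q)$ be the set of $d\in\oo$ with $|d|\ll Q$ and $|N_{k/\QQ}(d)|\gg Q^n$, for fixed implied constants. Such $d$ satisfy $|d^{-1}|\ll1/Q$. Write $F_{c,d}(x)=F(c+dx)$.

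\begin{lemma}\label{l:concat}
Given $t\geq3$, there are $s\geq1$ and $c'>0$, depending only on $t$ and $\eta$, with the following property. If $F$ is $1$-bounded and supported on $|x|\ll T$, and $1\leq Q\leq T^{1-\eta}$, then
$$
Q^{-n}\sum_{d\in\mathcal D(Q)}\ \E_{c\bmod d}\|F_{c,d}\|_{U^{t-1}(T/Q)}^{2^{t-1}}\lesssim\|F\|_{U^{s+1}(T)}^{c'}.
$$
\end{lemma}

\begin{proof}
Denote the left side by $\Theta$ and put $H=T/Q$. For finite multisets $E_l\subset\oo$, write
$$
[E_1,\dots,E_m]=T^{-n}\sum_x\E_{h_l,h_l'\in E_l}\Delta_{h_1-h_1'}\cdots\Delta_{h_m-h_m'}F(x).
$$
This is non-negative and $O(1)$. Let $E(d)=\{dh:|h|\leq H\}$. If $d\in\mathcal D(Q)$ and $F'$ is supported on $|x|\ll T$, then Cauchy--Schwarz in each class modulo $d$ gives
$$
H^{-n}\sum_{x,h\in\oo}\Delta_{dh}F'(x)\ll\sum_x\E_{h,h'\in E(d)}\Delta_{h-h'}F'(x).
$$
Applying this to each differencing variable in turn, we get $\Theta\ll\E_d[E(d),\dots,E(d)]$. Here there are $t-1$ entries, and $d$ now runs over all of $0<|d|\ll Q$.

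Fix a power of two $m\geq1/\eta$. The concatenation theorem of Kravitz, Kuca and Leng \cite[\S6]{KKL} (see also \cite[\S5 and App.~B]{GS}) provides $s,J,C$, depending only on $t$ and $m$, such that
$$
\Big(\E_d[E(d),\dots,E(d)]\Big)^C\ll\E_{d_1,\dots,d_J}[E_1,\dots,E_s].
$$
Here each $E_l$ is the sum of $m$ of the multisets $E(d_1),\dots,E(d_J)$, with distinct indices.

Let $\nu_l$ be the distribution of $h-h'$ for $h,h'\in E_l$, so that $\|\nu_l\|_2^2\leq\nu_l(0)$. The mean of $\nu_l(0)$ is the probability that $\sum_{a=1}^md_a(h_a-h_a')=0$, where $|h_a|,|h'_a|\leq H$. All the summands vanish with probability $O(H^{-nm})=O(T^{-n})$. Otherwise at least two are non-zero. A summand takes a given value $\xi\neq0$ with probability $\lesssim\tau(\xi)T^{-n}$. Conditioning on the other summands and applying Cauchy--Schwarz, we find that the mean of $\nu_l(0)$ is $\lesssim T^{-n}$.

Hence, for any $V>0$, we have $\|\nu_l\|_2^2\leq VT^{-n}$ for all $l$, apart from a proportion $\lesssim1/V$ of the tuples $(d_1,\dots,d_J)$. For the remaining tuples, Cauchy--Schwarz in the $s$ differences gives $[E_1,\dots,E_s]\leq V^{s/2}\|F\|_{U^{s+1}(T)}^{2^s}$. Taking $V=1/\|F\|_{U^{s+1}(T)}$ yields $\Theta^C\lesssim\|F\|_{U^{s+1}(T)}$.
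\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bil}]
Write $A=A_0$. Let $K_i^*$ act on $k^2$ by $\alpha\circ y=\ell_i^{-1}(\alpha\ell_iy)$. Since $M$ is large, a multiplier $\alpha$ acts invertibly on $\oo^2\otimes\ZZ_p$ for $p\in S$. It follows that $\{x\in\oo^2:\alpha\mid\ell_ix\}=\alpha\circ\oo^2$.

Let $\Phi$ be any real function supported on $0<|x|\ll T$, with $\Phi(x)\lesssim\tau(\ell_jx)^{O(1)}$. Substituting $x=\alpha\circ y$ and applying Cauchy--Schwarz in $y$ gives
$$
\Big|\sum_x(a_i*h)(\ell_ix)\Phi(x)\Big|^2\lesssim\frac{R}{A^{2n}}\sum_{\alpha,\alpha'}|C(\alpha,\alpha')|,\qquad
C(\alpha,\alpha')=\sum_{y\in\oo^2}\Phi(\alpha\circ y)\Phi(\alpha'\circ y).
$$
Call $(\alpha,\alpha')$ {\em generic} if the $2r-2$ closed points $\alpha^{-1}P_l$ and $\alpha'^{-1}P_l$, for $l\neq i$, are distinct. The group $K_i^*/k^*$ acts freely on the geometric points of $\PP^1_k\setminus P_i$. So each $\alpha$ belongs to $O(A^n)$ non-generic pairs. Since $\sum_\alpha C(\alpha,\alpha)\lesssim R$, these pairs contribute $\lesssim R^2A^{-n}$ in total. Thus the sum over $x$ is negligible provided that
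\begin{equation}\label{eq:goal}
C(\alpha,\alpha')\ll RA^{-3n}\quad\text{for all generic pairs.}
\end{equation}
We write $\omega w-\langle\omega\rangle w^\sharp=\omega(w-w^\sharp)+(\omega-\langle\omega\rangle)w^\sharp$ and treat the two terms in turn.

\smallskip
{\em The first term.} The fundamental lemma gives a majorant $\rho^+(\xi)=\sum_{\fe\mid\xi}\lambda_\fe$ for $\rho$, with $|\lambda_\fe|\leq1$ and $\N\fe\leq\exp((\log T)^{1/4})$, such that $\rho^+-\rho$ has mean $O(1/z)$ on $0<|\xi|\ll Y_j$. By Cauchy--Schwarz and the moments of $\tau$, replacing $\rho_j$ by $a_j*\rho^+$ causes a negligible error. We then telescope $w-w^\sharp$. This leaves functions
$$
\Phi(x)=\sum_{\fe\mid\ell_jx}c_\fe\prod_{l\geq3}F_l(\ell_lx),\qquad c_\fe\lesssim1,\quad\N\fe\leq R^{1/4-\eta/2},
$$
where the $F_l$ are $1$-bounded and one of them, $F$ say, obeys the bound \eqref{eq:gowers}.

Fix a generic pair. The $t=2r-4$ forms $\ell_l(\alpha\circ y)$ and $\ell_l(\alpha'\circ y)$, for $l\geq3$, are pairwise non-proportional. Let $\theta$ be one at which $F$ is evaluated. For each $\fe,\fe'$ we have a sum over
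$$
\Gamma(\fe,\fe')=\{y\in\oo^2:\ell_j(\alpha\circ y)\in\fe,\ \ell_j(\alpha'\circ y)\in\fe'\}.
$$
The ideal $\ff=\oo\cap\fe\cap\fe'$ has norm at most $T^{n(1-2\eta)}$. Choose a power of two $Q$ with $Q^n\asymp\N\ff$, and an element $d\in\ff\cap\mathcal D(Q)$. Then $d\oo^2\subset\Gamma(\fe,\fe')$.

We claim that $\theta:\Gamma(\fe,\fe')/d\oo^2\to\oo/d\oo$ has kernel of size $A^{O(1)}$. Write $\theta(u,v)=au+bv$, where $a\neq0$, say. Suppose that $y=(u,v)$ represents an element of the kernel. From $ay=(\theta y,0)+v(-b,a)$ we get $v(-b,a)\in\Gamma(\fe,\fe')$. The elements $\gamma=\ell_j(\alpha\circ(-b,a))$ and $\gamma'=\ell_j(\alpha'\circ(-b,a))$ are non-zero and of size $A^{O(1)}$, and $vN_{K_j/k}(\gamma\gamma')\in\ff$. Hence $aN_{K_j/k}(\gamma\gamma')y\in\ff\oo^2$. Since $[\ff:d\oo]\ll1$, the claim follows.

Now apply Lemma \ref{l:vn} on each coset of $d\oo^2$. The sum over $\Gamma(\fe,\fe')$ is
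$$
\ll A^{O(1)}RQ^{-n}\E_{c\bmod d}\|F_{c,d}\|_{U^{t-1}(T/Q)}.
$$
Each $d$ arises from at most $\tau(d\oo_j)^2$ pairs $\fe,\fe'$. H\"older's inequality and Lemma \ref{l:concat} therefore give $C(\alpha,\alpha')\lesssim A^{O(1)}R\exp(-c''\LL^3)$ for some $c''>0$. As $A=\exp(\LL^2)$, this proves \eqref{eq:goal}.

\smallskip
{\em The second term.} Replacing $\omega$ by $\omega-\langle\omega\rangle$, we assume that $\langle\omega\rangle=0$ and take $\Phi(x)=\omega(\ell_jx)\rho_j(\ell_jx)w^\sharp(x)$. Let $I(\fd,\fd')$ be the index of $\Gamma(\fd,\fd')$. It is at most $T^{n(1-4\eta)}$ and has no prime factor $p\leq z$. By \eqref{eq:lat},
$$
C(\alpha,\alpha')=\sum_{\fd,\fd'}\frac{\omega_\fd\omega_{\fd'}}{I(\fd,\fd')}\big(C_0+O(Rz^{-1/2})\big),
$$
where $C_0\lesssim R$ does not depend on $\fd,\fd'$.

If $\N\fd$ and $\N\fd'$ are coprime, then $I(\fd,\fd')=\N\fd\,\N\fd'$. Suppose instead that they share a prime $p>z$. Then $p^2\mid I(\fd,\fd')$. Otherwise the two conditions would define the same submodule of index $p$ locally at $p$. The quadratic forms $N_{K_j/k}\ell_j(\alpha\circ y)$ and $N_{K_j/k}\ell_j(\alpha'\circ y)$ would then have a common projective zero modulo a prime above $p$. This is impossible, since their resultant is non-zero and has norm $A^{O(1)}<z$.

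There are $O(1)$ choices for the parts of $\fd,\fd'$ above each prime. Hence $\sum1/I(\fd,\fd')\lesssim1$, and
$$
\sum_{\fd,\fd'}\frac{\omega_\fd\omega_{\fd'}}{I(\fd,\fd')}-\langle\omega\rangle^2\lesssim\sum_{p>z}p^{-2}\ll1/z.
$$
Thus $C(\alpha,\alpha')\lesssim Rz^{-1/2}$, which again proves \eqref{eq:goal}.
\end{proof}

\section{Split values}\label{s:split}

\begin{proof}[Proof of Theorem \ref{t:2} in case {\rm(A)}]
Consider $\sum_xf_1(\ell_1x)\rho_2(\ell_2x)w(x)$. By Proposition \ref{p:bil}, with $h=g_1$ and $\omega=1$, we may replace $w$ by $w^\sharp$ with negligible error. By \eqref{eq:model} we may then replace $f_1$ by $f_1^\sharp$. Since $f_2^\sharp\lesssim\rho_2$, Lemma \ref{l:main} shows that the original sum is positive. Any $x$ contributing to it is as required, condition (2) being empty for $i=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2} in case {\rm(B)}]
Put
$$
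m(x)=\rho_1(\ell_1x)\rho_2(\ell_2x)w(x),\qquad m^\sharp(x)=\rho_1(\ell_1x)\rho_2(\ell_2x)w^\sharp(x),\qquad\mathfrak M=\sum_xm^\sharp(x).
$$
Then $\mathfrak M\gg R(\log T)^{-O(1)}$ by Lemma \ref{l:main}.

Let $i\in\{1,2\}$ and let $\xi\in\oo_i$ be non-zero. Let $G(\xi)$ be the indicator function of the property that all large prime divisors of $\xi$ split in $L_i$. Define $G'(\xi)$ in the same way, using only the large primes of norm less than $R^{1/6}$. Finally, put
$$
\beta(\xi)=\frac{2}{\eta\log R}\sum_{\substack{\fb\mid\xi\\R^\eta<\N\fb\leq R^{2\eta}}}\log\N\fb,\qquad
\epsilon=2\Big(\frac{e^\gamma\log z}{\pi\log R}\Big)^{1/2},
$$
where $\fb$ runs over split primes and $\gamma$ is Euler's constant. The prime ideal theorem gives $\langle\beta\rangle=1+o(1)$. None of $G,G',\beta$ changes when $\xi$ is multiplied by a multiplier.

\smallskip
{\em The density of split values.} We claim that for $i=1,2$,
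\begin{equation}\label{eq:good}
\sum_xm^\sharp(x)(\beta G)(\ell_ix)\geq(1+o(1))\epsilon\mathfrak M.
\end{equation}
Open up $\rho_i$ and write $\ell_ix=\alpha\xi$. On the support of $w^\sharp$, the element $\xi$ is a local norm from $L_i$ at all places above $S\cup\{\infty\}$, and its part above $S$ is a fixed ideal $\fa$. Let $\fy$ be a product of large split primes, with $\log\N\fy/\log R$ in a fixed compact subinterval of $(1-2\eta,1-\eta)$. Suppose that $(\xi)=\fa\fy\fb$ with $\fb$ prime. Then $R^\eta<\N\fb\leq R^{2\eta}$, and $\fb$ splits by Artin reciprocity. Hence
$$
(\rho\beta G)(\xi)\geq\frac{2}{\eta\log R}\sum_\fy\Lambda_{\fa\fy}(\xi).
$$
Let $V=\prod_{\fp\mid p\leq z}(1-1/\N\fp)$. Comparing \eqref{eq:prime} with \eqref{eq:lat}, we see that replacing $\rho(\xi)$ by $\Lambda_{\fa\fy}(\xi)$ turns $\mathfrak M$ into $(1+o(1))\mathfrak M/(\kappa_{K_i}V\N\fy)$, uniformly in $\fy$. Mertens' theorem gives $\kappa_{K_i}V\sim e^{-\gamma}/\log z$.

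It remains to sum $1/\N\fy$. For fixed $\sigma>0$, the prime ideal theorem gives
$$
\prod_{\fp\text{ large, split}}\big(1-\N\fp^{-1-\sigma/\log R}\big)^{-1}\sim\Big(\frac{e^{-\gamma}\log R}{\sigma\log z}\Big)^{1/2}.
$$
Place mass $(e^\gamma\log z/\log R)^{1/2}/\N\fy$ at $\log\N\fy/\log R$, for each product $\fy$ of large split primes. By the continuity theorem for Laplace transforms, these measures converge on compact intervals to $(\pi t)^{-1/2}dt$. The left side of \eqref{eq:good} is therefore at least
$$
(1+o(1))\frac{\epsilon\mathfrak M}{\eta}\int_{1-2\eta}^{1-\eta}t^{-1/2}dt,
$$
which proves the claim.

\smallskip
{\em The sieve.} We use the half-dimensional sieve (\cite{Iw}, \cite[Chs.~11 and 14]{FI}), applied to prime ideals ordered by norm as in \cite{Col}. The product of $1-1/\N\fp$ over the large inert primes with $\N\fp<R^{1/6}$ is asymptotic to $(6\log z/\log R)^{1/2}$. So for fixed $1<u\leq3$, the sieve provides divisor sums $\lambda_u^-\leq G'\leq\lambda_u^+$, of level $R^{u/6}$ and involving only inert primes, with
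$$
\langle\lambda_u^+\rangle\leq\big(\sqrt{6/u}\,\phi^+(u)+o(1)\big)\epsilon,\qquad
\langle\lambda_u^-\rangle\geq\big(\sqrt{6/u}\,\phi^-(u)+o(1)\big)\epsilon.
$$
Here $2(e^\gamma/\pi u)^{1/2}\phi^\pm(u)$ are the usual sieve functions. Explicitly, $\phi^-(u)=\log(\sqrt u+\sqrt{u-1})$, while $\phi^+(u)=1$ for $u\leq2$ and
$$
\phi^+(u)=1+\frac12\int_2^u\frac{\phi^-(t-1)}{\sqrt{t(t-1)}}\,dt,\qquad 2\leq u\leq3.
$$
We have $2\phi^-(3/2)=\log(2+\sqrt3)>1.3169$. Since $\phi^-(t-1)\leq\sqrt{t-2}$, Cauchy--Schwarz gives
$$
\sqrt2\,\phi^+(3)\leq\sqrt2\Big(1+\tfrac12\sqrt{\log(9/8)}\Big)<1.6569.
$$
Put $\lambda^\pm=\lambda^\pm_{3/2-18\eta}$ and $\lambda'=\lambda^+_{3-18\eta}$. By continuity we can fix $\eta$ so small that, for large $T$,
\begin{equation}\label{eq:means}
\langle\beta\lambda^-\rangle\geq1.316\,\epsilon,\qquad\langle\beta\lambda^+\rangle\leq2.001\,\epsilon,\qquad\langle\beta\lambda'\rangle\leq1.657\,\epsilon.
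\end{equation}
The divisor sums $\beta\lambda^\pm$ have level $R^{1/4-\eta}$. The divisor sum $\beta\lambda'$ has level $R^{1/2-\eta}$, so it can be summed against $m^\sharp$ by \eqref{eq:lat}. Together with \eqref{eq:good}, this gives
\begin{equation}\label{eq:bad}
0\leq\sum_xm^\sharp(x)\big(\beta(G'-G)\big)(\ell_2x)\leq(0.657+o(1))\epsilon\mathfrak M.
\end{equation}

\smallskip
{\em Switching.} Since $0\leq G\leq G'\leq\lambda^+$ and $\lambda^-\leq G'$, we have
$$
G(\ell_1x)G(\ell_2x)\geq G(\ell_1x)\lambda^-(\ell_2x)-\lambda^+(\ell_1x)\,(G'-G)(\ell_2x).
$$
Multiply by $m(x)\beta(\ell_1x)\beta(\ell_2x)$ and sum over $x$. To the first term on the right we apply Proposition \ref{p:bil} with $i=1$, $h=\rho\beta G$ and $\omega=\beta\lambda^-$. To the second we apply it with $i=2$, $h=\rho\beta(G'-G)$ and $\omega=\beta\lambda^+$. From \eqref{eq:good}--\eqref{eq:bad} we obtain
$$
\sum_xm(x)(\beta G)(\ell_1x)(\beta G)(\ell_2x)\geq\big(1.316-2.001\times0.657+o(1)\big)\epsilon^2\mathfrak M>0.
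$$
Take any $x$ contributing to the left side. It satisfies (1), and it satisfies (2) for $i\geq3$. For $i=1,2$, a prime outside $S$ dividing $\ell_ix$ is either a large split prime or is generated by a multiplier. So (2) holds for these indices too.
\end{proof}

\section{Descent and fibrations}\label{s:des}

In this section we choose the coordinate on $\PP^1_k$ so that the fibre at infinity is split. We let $P_1,\dots,P_r$ be the points with non-split fibre, together with one further $k$-point of $\mathbb A^1_k$.

\begin{proof}[Proof of Theorem \ref{t:3}]
Choose extensions $L_i/K_i$ that split the fibres, quadratic at the points of degree $2$. Let $U=\PP^1_k\setminus\{P_1,\dots,P_r\}$. The map $\mathcal W_{\mathbf b}\to U$ given by $(u:v)$ is a torsor of the torus $\mathcal T$ defined by
$$
1\to\mathcal T\to\mathbb G_m\times\prod_iR_{L_i/k}\mathbb G_m\to\prod_iR_{K_i/k}\mathbb G_m\to1,
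$$
where $(c,(y_i))$ maps to $(c^{-1}N_{L_i/K_i}(y_i))$. By Hilbert's Theorem 90, its twists are again of the form $\mathcal W_{\mathbf b}$. Open descent \cite[Prop.~3.1]{BMS} therefore shows that any point of $X(\A_k)^\Br$ can be approximated by the image of an adelic point of $X_U\times_U\mathcal W_{\mathbf b}$, for some $\mathbf b$.

Fix such an adelic point and a large set $S$ of primes, including those below the places where we wish to approximate. After a small perturbation, its components above $S\cup\{\infty\}$ lie on smooth fibres and avoid the finitely many exceptional $k$-fibres. Theorem \ref{t:2} gives $t=(u:v)\in U(k)$ close to their images. By the implicit function theorem, $X_t$ has local points close to the given ones above $S\cup\{\infty\}$.

For $S$ large, the fibration has a model with the following standard property (see \cite{Sk}). A fibre over a finite field outside $S$ is split, except possibly at the reduction of some $P_i$ modulo a prime of $K_i$ with no prime of relative degree $1$ in $L_i$. If $t$ meets $P_i$ at a prime of $K_i$, then that prime divides $u-e_iv$. So condition (2) shows that $X_t$ has split reduction at every place outside $S$. It has local points there by the Lang--Weil estimates and Hensel's lemma. The Hasse principle and weak approximation on $X_t$ complete the proof.
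\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
A degenerate fibre is geometrically a pair of distinct lines, so it is split by a quadratic extension. Smooth conics satisfy the Hasse principle and weak approximation. Thus Theorem \ref{t:3} applies. A degenerate fibre above a $k$-point contains a $k$-point, namely its singular point. Since $\Br(X)$ is finite modulo constants, $X(\A_k)^\Br$ is then a non-empty open subset of $X(\A_k)$, and Zariski density follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:4}]
The points $P_i$ include a $k$-point and all points with non-split fibre. In this situation, \cite[Cor.~9.24]{HW} reduces the theorem to \cite[Conj.~9.1]{HW} for $P_1,\dots,P_r$ and arbitrary $L_i,b_i$ (compare \cite[\S2]{BS}).

That conjecture asserts the following. Let $\Sigma$ be a finite set of places of $k$, containing the real places and those above which some $b_i$ is not a unit or some $L_i/K_i$ ramifies. For $\nu\in\Sigma$, let $t_\nu\in k_\nu$ be such that each $(t_\nu-e_i)/b_i$ is a norm from $(L_i\otimes_kk_\nu)^*$. Then there is $t\in k$, arbitrarily close to the $t_\nu$, such that $L_i$ has a prime of relative degree $1$ above every prime of $K_i$ outside $\Sigma$ at which $t-e_i$ has positive valuation.

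By \cite[Rem.~9.3(iii)]{HW} we may enlarge $\Sigma$ to the set of all places above $S\cup\{\infty\}$, with $S$ as in Theorem \ref{t:2}. Apply case (A) to the local points $(t_\nu,1)$ and put $t=u/v$. Since $v$ is integral outside $S$, a prime outside $S$ at which $t-e_i$ has positive valuation divides $u-e_iv$. Thus $t$ has the required properties.
\end{proof}

\end{document}
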